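\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathrm{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Entropy dissipation at a beam splitter and stability of the quantum entropy power inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
When two independent states of $n$ bosonic modes meet at a beam splitter of transmissivity $\lambda$, the von Neumann entropy of the output is at least the weighted mean of the input entropies. We prove that the deficit in this inequality is at least $c\,\lambda(1-\lambda)$ times the squared purified distance from the inputs to a pair of Gaussian states with equal covariance matrices. The constant $c$ is absolute, and both the exponent and the dependence on $\lambda$ are optimal. The proof compares a product state with its flattening under a collision, as in the entropy method for the uniform reshuffling model. It also shows that Gaussianity of a pure state can be tested to accuracy $\eps$ with the optimal number $\Theta(\eps^{-2})$ of copies, whatever the number of modes and the energy.
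\end{abstract}

\section{Introduction}

Continuous-variable quantum information describes light and other bosonic fields by states on $L^2(\R^n)$. Gaussian states are central to it, as equilibria of the standard noise models and as optimizers of many entropy inequalities; see \cite{Serafini} for an overview. There are two reasons to ask how rigid this optimality is. In the laboratory, one wants to certify from a few simple measurements that a source is nearly Gaussian. In analysis, a sharp inequality raises the question of whether its near-optimizers are close to its optimizers.

We study the basic binary interaction of the theory. Two independent $n$-mode systems $X,Y$, in states $\rho,\sigma$, enter a beam splitter:
\begin{equation}\label{rule}
(X,Y)\leadsto(Z,T)=(aX+bY,\,-bX+aY),\qquad a=\sqrt\lambda,\quad b=\sqrt{1-\lambda}.
\end{equation}
Let $\rho\boxplus_\lambda\sigma$ be the state of $Z$ and $S(\rho)=-\tr\rho\log\rho$. The quantum entropy power inequality of K\"onig and Smith \cite{KS} (see also \cite{DMG,DT18}), in its linear form, reads
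\begin{equation}\label{EPI}
\delta_\lambda(\rho,\sigma):=S(\rho\boxplus_\lambda\sigma)-\lambda S(\rho)-(1-\lambda)S(\sigma)\ge0 .
\end{equation}
It is a standard tool for bounding capacities of bosonic channels. Gaussian states with the same covariance matrix give equality.

For random vectors, stability of the corresponding inequality has been studied since \cite{CS}. Quantitative bounds were obtained under spectral gap or log-concavity assumptions \cite{BBN,CFP,EM}, and stability in weak or $L^1$ distance under little or no moment assumption \cite{GK,EGK}. To our knowledge, no quantitative stability estimate was available for \eqref{EPI}. The closest quantum results concern two related characterizations of Gaussian states. Cuesta \cite{Cuesta} proved that the inputs of \eqref{rule} are nearly Gaussian if the outputs are nearly independent in trace norm, with constants that depend on the number of modes and on moments. Girardi et al.\ \cite{Girardi} test Gaussianity of pure states through the rotation invariance of tensor powers. To reject states at a given distance from the Gaussians, their guarantees use an energy bound and a number of copies that grows polynomially with the number of modes.

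Here we settle the stability problem for \eqref{EPI}. Theorem \ref{main} bounds the deficit below by $c\,\lambda(1-\lambda)$ times the squared distance to the equality cases, for all states of finite energy and with $c$ absolute. It gives a quantum Darmois--Skitovich theorem in terms of mutual information, and a remainder term in the sharp entropy contraction of Gaussian attenuators \cite{CM,DH}. Theorem \ref{test} removes the number of modes and the energy from the cost of testing Gaussianity.

Our proof has a parallel in the work of Cao, Jabin and Motsch \cite{CJM} on the uniform reshuffling model, where two agents share their total wealth at random. This is what a Haar-random beam splitter does to two classical intensities. They express the entropy dissipation through relative entropies between the product law $q\otimes q$ and its \emph{flattening} along the lines $x+y=\text{const}$. Many laws are flat, and it is the product structure that singles out the equilibrium. Near equilibrium, orthogonal polynomials give a spectral gap and the nonlinear terms are of higher order. We use an analogue of their flattening for four copies of a quantum state. Flattening suits the quantum setting because it is a channel. By contrast, one cannot condition on the value of a quantum system, and small conditional mutual information does not imply closeness to a Markov chain \cite{ILW}.

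We borrow several other ideas. The symmetry we use belongs to the family considered in \cite{GNW,Girardi}. Expansion around the nearest optimizer is the method of \cite{BE}, and of \cite{HM} for the product test. Passing from local to global stability along a flow follows \cite{Christ,DEFFL}. Rotating two copies is the doubling argument of \cite{GN}, four-copy entropy computations of a similar kind appear in \cite{GGMT}, and classical deficits are compared in \cite{Courtade} when one summand is Gaussian.

Section \ref{s2} sets up the model and lists the results that we quote. Section \ref{s3} proves that a state whose fourth tensor power is almost flat is almost Gaussian. The entropy estimates and the main theorem occupy section \ref{s4}, and section \ref{s5} treats the test. A lemma on Gaussian states is proved in the appendix.

\section{The beam splitter and its properties}\label{s2}

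Notation is fixed in section \ref{s21}. Standard facts on distances and Gaussian states are gathered in section \ref{s22}, and three known entropy inequalities in section \ref{s23}. Section \ref{s24} introduces the four-copy collision. Logarithms are natural, and $C$ denotes absolute constants.

\subsection{Linear combinations of bosonic systems}\label{s21}

Let $\HH_n=L^2(\R^n)$, with vacuum $\Omega$, photon number $N$ and parity $\Pi=(-1)^N$. We identify a unit vector with its pure state when convenient. A state has \emph{finite energy} if $\tr\rho N<\infty$, and its entropy is then finite. Every state satisfies
\begin{equation}\label{markov}
\langle\Omega,\rho\,\Omega\rangle\ge1-\tr\rho N .
\end{equation}

Let $X_1,\dots,X_k$ be $n$-mode systems with vectors of quadratures $R_1,\dots,R_k$. For a unit vector $u\in\R^k$, we write $\sum u_iX_i$ for the $n$-mode subsystem with quadratures $\sum u_iR_i$. Orthonormal vectors define distinct tensor factors, whose joint entropy depends only on the span of the vectors. For $O\in\mathrm O(k)$, the unitary
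\[
(\Gamma(O)\Psi)(x)=\Psi(O^{-1}x),\qquad x\in(\R^n)^k,
\]
replaces $X_i$ by $\sum_jO_{ij}X_j$. Systems are \emph{independent} if their joint state is a product.

We abbreviate $\boxplus_{1/2}$ to $\boxplus$. The state of $m^{-1/2}(X_1+\dots+X_m)$, for independent copies of $\rho$, is denoted by $\rho_m$, so that $\rho_{2m}=\rho_m\boxplus\rho_m$. The \emph{loss channel} is $\LL_\mu\rho=\rho\boxplus_\mu\Omega$. The path $\mu\mapsto\LL_\mu\rho$ is continuous in trace norm on $[0,1]$ and joins $\Omega$ to $\rho$. The channel $\LL_\mu^{\otimes k}$ commutes with conjugation by $\Gamma(O)$, because $\Omega^{\otimes k}$ is rotation invariant.

The deficit $\delta_\lambda$ is additive under tensor products. It is unchanged when either input is displaced in phase space.

\subsection{Distances and Gaussian states}\label{s22}

The fidelity and the purified distance are
\[
F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1^2,\qquad d(\rho,\sigma)=\sqrt{1-F(\rho,\sigma)} .
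\]
We write $\DD(\rho\|\sigma)$ for the relative entropy. For the following facts see \cite{OP,Tom}.
\begin{itemize}
\item[(D1)] $d$ is a metric that does not increase under channels, and $\frac12\|\rho-\sigma\|_1\le d(\rho,\sigma)\le\|\rho-\sigma\|_1^{1/2}$. The first inequality is an equality for pure states. The fidelity is multiplicative, and $F(\psi,\sigma)=\langle\psi,\sigma\psi\rangle$ for pure $\psi$.
\item[(D2)] The distance $\|\sqrt\rho-\sqrt\sigma\|_2$ does not increase under channels. Its square is at most $\|\rho-\sigma\|_1$, and at most $\DD(\rho\|\sigma)$. Moreover $\tr\sqrt\rho\sqrt\sigma\ge F(\rho,\sigma)$.
\end{itemize}
Through its integral kernel, $\sqrt\rho$ is a unit vector of $\HH_{2n}$, and its reduced state on the first $n$ modes is $\rho$.

A state is Gaussian if its characteristic function is Gaussian, and \emph{centered} if its mean vanishes. Pure Gaussian states are called Gaussian vectors. We use the following facts \cite{Folland,Serafini}, where $\mathbf 1=(1,\dots,1)$.
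\begin{itemize}
\item[(G1)] Gaussian unitaries are products of displacements and metaplectic operators. Up to phases, they act transitively on Gaussian vectors, and metaplectic operators act transitively on centered ones. If $W$ is metaplectic, $W^{\otimes k}$ commutes with every $\Gamma(O)$. If $W$ is a displacement, this holds when $O\mathbf1=\mathbf1$.
\item[(G2)] If $G$ is Gaussian, then $G^{\otimes k}$ is invariant under $\Gamma(O)$ when $O\mathbf1=\mathbf1$, and under every $\Gamma(O)$ when $G$ is centered. If $G,G'$ are centered Gaussian states with covariances $V,V'$, then $G\boxplus_\lambda G'$ is centered Gaussian with covariance $\lambda V+(1-\lambda)V'$.
\item[(G3)] Reduced states of Gaussian states are Gaussian, and every Gaussian state is a mixture of pure ones. If $G$ is (centered) Gaussian, then $\sqrt G$ is a (centered) Gaussian vector of $\HH_{2n}$.
\item[(G4)] A centered Gaussian vector $g$ has squeezing parameters $r_j$ with $|\langle\Omega,g\rangle|^{-2}=\prod_j\cosh r_j$ and $\langle g,Ng\rangle=\sum_j(\cosh^2r_j-1)$. Hence $\langle g,Ng\rangle\le|\langle\Omega,g\rangle|^{-4}-1$.
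\item[(G5)] In the Bargmann representation, $\HH_m$ is a reproducing kernel space of entire functions on $\mathbb C^m$. There $\Omega=1$, the operator $N$ counts the degree, and $\Gamma(O)$ is again a change of variables. The Gaussian vectors are the unit vectors $e^q$ with $q$ a polynomial of degree at most $2$.
\end{itemize}
We set $\dist(\rho)=\inf\{d(\rho,G):G\text{ Gaussian}\}$.

\subsection{Three entropy inequalities}\label{s23}

As usual, $S(A|M)=S(AM)-S(M)$ and $I(A:B|M)=S(A|M)-S(A|BM)$. Strong subadditivity says that the latter is non-negative. In the statements below, all systems are bosonic and have finite energy.
\begin{itemize}
\item[(E1)] \emph{Conditional entropy power inequality} \cite{DT18}. If $XM_1$ is independent of $YM_2$, then
\[
S(aX+bY\,|\,M_1M_2)\ge\lambda S(X|M_1)+(1-\lambda)S(Y|M_2).
\]
\item[(E2)] \emph{Generalized strong subadditivity} \cite{DT24}. Let $u_j\in\R^2$ be unit vectors and $c_j\ge0$, with $\sum_jc_ju_ju_j^{\mathsf T}=\mathrm{Id}$. For every joint state of two $n$-mode systems $A_1,A_2$ and a system $M$,
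\[
S(A_1A_2|M)\le\sum_jc_j\,S(u_{j1}A_1+u_{j2}A_2\,|\,M).
\]
The additive constant in \cite{DT24} is the classical Brascamp--Lieb constant in logarithmic form, which vanishes for such geometric data.
\item[(E3)] \emph{Recoverability} \cite{FR}, valid in separable Hilbert spaces by \cite{SFR}. For every state $\omega_{AMB}$ there is a channel $\mathcal R$ from $M$ to $MB$ such that $F(\omega_{AMB},\mathcal R\,\omega_{AM})\ge e^{-I(A:B|M)}$. In particular $d(\omega_{AMB},\mathcal R\,\omega_{AM})^2\le I(A:B|M)$.
\end{itemize}

\subsection{The four-copy collision}\label{s24}

Two layers of balanced beam splitters transform four systems into
\begin{equation}\label{hadamard}
\begin{aligned}
M&=\tfrac12(X_1+X_2+X_3+X_4),&A_1&=\tfrac12(X_1+X_2-X_3-X_4),\\
A_2&=\tfrac12(X_1-X_2+X_3-X_4),&A_3&=\tfrac12(X_1-X_2-X_3+X_4).
\end{aligned}
\end{equation}
Our collision keeps $M$ and changes the sign of each $A_j$. It is the self-adjoint unitary
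\[
\Gamma=\Gamma(O),\qquad O_{ii}=-\tfrac12,\qquad O_{ij}=\tfrac12\quad(i\ne j).
\]
It conserves the total amplitude and the total photon number, and $O\mathbf1=\mathbf1$. The \emph{flattening} of a four-copy state $\omega$ is $\bar\omega=\frac12(\omega+\Gamma\omega\Gamma)$. We measure how far a product state is from being flat by
\begin{equation}\label{defE}
E(\rho)=\big\|\sqrt{\rho^{\otimes4}}-\Gamma\sqrt{\rho^{\otimes4}}\,\Gamma\big\|_2 .
\end{equation}
Conjugation by $\Gamma$ changes both variables of an integral kernel in the same way. Therefore
\begin{equation}\label{lift}
E(\rho)=\|\phi^{\otimes4}-\Gamma\phi^{\otimes4}\|,\qquad\phi=\sqrt\rho\in\HH_{2n},
\end{equation}
where $\Gamma$ now denotes the same collision for systems of $2n$ modes.

\section{Almost flat product states: linearization and loss}\label{s3}

We linearize around a Gaussian vector in section \ref{s31} and obtain a spectral gap that does not depend on the number of modes. In section \ref{s32}, the loss channel turns this local bound into a global one. No energy assumption is made in this section.

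\subsection{Linearization around the vacuum}\label{s31}

\begin{lemma}\label{gap}
Let $\phi=\alpha\Omega+\sum_{k\ge3}\phi_k$ be a unit vector of $\HH_m$, with $\alpha\ge0$ and $N\phi_k=k\phi_k$. If $\beta=\sqrt{1-\alpha^2}\le\frac15$, then
\[
\|\phi^{\otimes4}-\Gamma\phi^{\otimes4}\|\ge\tfrac54\,\beta .
\]
\end{lemma}

\begin{proof}
In the Bargmann representation, with variables $z_1,\dots,z_4\in\mathbb C^m$, write
\[
\phi^{\otimes4}=\alpha^4+u+w,\qquad u=\alpha^3\sum_{i=1}^4\sum_{k\ge3}\phi_k(z_i).
\]
Here $w$ collects the terms in which at least two factors differ from the vacuum. The terms of the expansion are orthogonal, so $\|u\|^2=4\alpha^6\beta^2$. Also, $\|w\|^2$ is the probability that at least two out of four independent events of probability $\beta^2$ occur, so $\|w\|^2\le6\beta^4$.

The collision sends $\phi_k(z_j)$ to $\phi_k(\sum_iO_{ij}z_i)$. The orthogonal projection onto functions of $z_i$ alone sets the other variables to zero, and so gives $O_{ij}^k\,\phi_k(z_i)$. For $k\ge3$,
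\[
\sum_{i,j}O_{ij}^k=4\,\frac{3+(-1)^k}{2^k}\le1 .
\]
It follows that $\langle u,\Gamma u\rangle\le\alpha^6\beta^2$ and $\|u-\Gamma u\|^2\ge6\alpha^6\beta^2$. Constants are fixed by $\Gamma$, whence
\[
\|\phi^{\otimes4}-\Gamma\phi^{\otimes4}\|\ge\|u-\Gamma u\|-2\|w\|\ge\sqrt6\,\beta\,(\alpha^3-2\beta).
\]
For $\beta\le\frac15$ we have $\alpha^3-2\beta\ge0.54$, and $0.54\sqrt6>\frac54$.
\end{proof}

\begin{remark}
The numbers $(3+(-1)^k)2^{-k}$ play the role of the Laguerre eigenvalues in \cite[Section 3.1]{CJM}. They equal $1$ for $k=1,2$, and these degrees span the tangent space to the Gaussian vectors.
\end{remark}

For a unit vector $\phi$, let $\alpha(\phi)=\sup_g|\langle g,\phi\rangle|$ over Gaussian vectors $g$, and let $\beta(\phi)=\sqrt{1-\alpha(\phi)^2}$. The function $\alpha$ is $1$-Lipschitz. It is positive because coherent states span a dense subspace.

\begin{proposition}\label{local}
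The supremum defining $\alpha(\phi)$ is attained. If $\beta(\phi)\le\frac15$, then $\|\phi^{\otimes4}-\Gamma\phi^{\otimes4}\|\ge\frac54\beta(\phi)$.
\end{proposition}

\begin{proof}
A maximizing sequence $e^{q_j}$ has a subsequence converging weakly to some $g$, with $\|g\|\le1$ and $|\langle g,\phi\rangle|=\alpha(\phi)>0$. By (G5) the convergence is locally uniform, so $g$ has no zeros by Hurwitz's theorem. The affine maps $\nabla q_j$ converge to $\nabla g/g$. Thus $g=e^q$ with $\deg q\le2$, and $g/\|g\|$ is a maximizer.

By (G1) we may assume that the maximizer is $\Omega$ and that $\langle\Omega,\phi\rangle=\alpha(\phi)$. Let $q$ be homogeneous of degree $1$ or $2$. For small $t\in\mathbb C$, the function $e^{tq}$ is a multiple of a Gaussian vector. It equals $1+tq+O(|t|^2)$ in $\HH_m$, and its norm is $1+O(|t|^2)$. Maximality therefore forces $\langle q,\phi\rangle=0$, and Lemma \ref{gap} applies.
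\end{proof}

\subsection{From local to global}\label{s32}

Loss does not preserve pure states. This is no obstacle, since \eqref{lift} turns every mixed state back into a vector.

\begin{theorem}\label{rigid}
For every $n$ and every state $\rho$ on $\HH_n$, there is a Gaussian state $G$ with $d(\rho,G)\le4E(\rho)$. Conversely, $E(\rho)\le6\dist(\rho)$.
\end{theorem}

\begin{proof}
We claim that $\beta(\sqrt\rho)\le4E(\rho)$. If $\beta(\sqrt\rho)\le\frac15$, this follows from \eqref{lift} and Proposition \ref{local}. Otherwise consider $\mu\mapsto\beta(\sqrt{\LL_\mu\rho})$. It is continuous by (D2) and vanishes at $\mu=0$, so it equals $\frac15$ at some $\mu$. Now $E(\rho)$ is the distance in (D2) between $\rho^{\otimes4}$ and $\Gamma\rho^{\otimes4}\Gamma$, and $\LL_\mu^{\otimes4}$ commutes with the collision. Hence
\[
E(\rho)\ge E(\LL_\mu\rho)\ge\tfrac54\cdot\tfrac15\ge\tfrac14\beta(\sqrt\rho),
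\]
which proves the claim. Let $G$ be the reduced state of a Gaussian vector attaining $\alpha(\sqrt\rho)$. By (D1) and (G3), $G$ is Gaussian and $d(\rho,G)\le\beta(\sqrt\rho)$.

Conversely, for any Gaussian $G$, the operator $\sqrt{G^{\otimes4}}$ commutes with $\Gamma$. By (D2),
\[
E(\rho)^2\le4\big\|\sqrt{\rho^{\otimes4}}-\sqrt{G^{\otimes4}}\big\|_2^2\le8\big(1-F(\rho,G)^4\big)\le32\,d(\rho,G)^2.\qedhere
\]
\end{proof}

\section{Entropy dissipation}\label{s4}

The main theorem and two consequences come first, in section \ref{s41}. In section \ref{s42}, flattening settles the case of equal inputs and $\lambda=\frac12$. Section \ref{s43} reduces general deficits to that case, which shows that each input is nearly Gaussian. Section \ref{s44} compares the two Gaussian states so obtained, and section \ref{s45} concludes. All states in this section have finite energy.

\subsection{Main result}\label{s41}

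\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. For every $n\ge1$, every $\lambda\in(0,1)$ and all states $\rho,\sigma$ of finite energy on $\HH_n$, there are Gaussian states $G,G'$ with the same covariance matrix such that
\begin{equation}\label{maineq}
\delta_\lambda(\rho,\sigma)\ge c\,\lambda(1-\lambda)\,\big(d(\rho,G)^2+d(\sigma,G')^2\big).
\end{equation}
In particular, equality holds in \eqref{EPI} exactly for Gaussian states with the same covariance matrix.
\end{theorem}

By (D1), the same bound holds with the trace distance in place of $d$.

\begin{remark}
Neither the exponent $2$ nor the factor $\lambda(1-\lambda)$ can be improved. Let $\rho,\sigma$ be one-mode thermal states with mean photon numbers $1$ and $1+t$, where $0<t\le1$. The entropy of the thermal state of mean $x$ has second derivative $-1/(x^2+x)$, so $\delta_\lambda(\rho,\sigma)\le\lambda(1-\lambda)t^2/4$. The largest eigenvalues of $\rho$ and $\sigma$ are $1/2$ and $1/(2+t)$, while $G$ and $G'$ have the same spectrum. Hence $d(\rho,G)+d(\sigma,G')\ge t/6$ for every admissible pair.
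\end{remark}

\begin{corollary}
The mutual information $I(Z:T)$ between the outputs of \eqref{rule} is at least the right-hand side of \eqref{maineq}.
\end{corollary}

\begin{proof}
We have $I(Z:T)=S(Z)+S(T)-S(\rho)-S(\sigma)=\delta_\lambda(\rho,\sigma)+\delta_{1-\lambda}(\Pi\rho\Pi,\sigma)$, and the last term is non-negative.
\end{proof}

\begin{corollary}
Let $\gamma\propto e^{-H}$, where $H$ is a positive definite quadratic form in the quadratures, and let $\gamma_\xi$ be its displacements. Then
\[
\DD(\rho\boxplus_\lambda\gamma\,\|\,\gamma)\le\lambda\,\DD(\rho\|\gamma)-\frac c2\,\lambda(1-\lambda)\inf_\xi d(\rho,\gamma_\xi)^2 .
\]
\end{corollary}

\begin{proof}
As $\gamma$ is centered, the mean of $H$ in $\rho\boxplus_\lambda\gamma$ is $\lambda\tr\rho H+(1-\lambda)\tr\gamma H$. Therefore $\lambda\DD(\rho\|\gamma)-\DD(\rho\boxplus_\lambda\gamma\|\gamma)=\delta_\lambda(\rho,\gamma)$. Apply Theorem \ref{main} and let $\xi$ be the displacement taking $G'$ to $G$. Then $d(\rho,\gamma_\xi)\le d(\rho,G)+d(\gamma,G')$.
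\end{proof}

Without the last term, this is the sharp entropy contraction for the quantum Ornstein--Uhlenbeck semigroup \cite{CM,DH}. The remainder is a quantum counterpart of the one found in \cite{DEFFL} for the Gaussian logarithmic Sobolev inequality.

\subsection{Flattening and the self-deficit}\label{s42}

Let $\kappa(\rho)=\delta_{1/2}(\rho,\rho)=S(\rho_2)-S(\rho)$. The next lemma parallels the comparison in \cite{CJM}: $\kappa$ controls the relative entropy between a product state and its flattening.

\begin{lemma}\label{flat}
For $\omega=\rho^{\otimes4}$ we have $\DD(\omega\|\bar\omega)\le4\kappa(\rho)$. Consequently there is a Gaussian state $G$ with $d(\rho,G)^2\le256\,\kappa(\rho)$.
\end{lemma}

\begin{proof}
Use the systems \eqref{hadamard}. For each $j$, the two systems $(M\pm A_j)/\sqrt2$ are normalized sums of disjoint pairs of the $X_i$. They are thus independent copies of $\rho_2$, and $S(MA_j)=2S(\rho_2)$. The collision exchanges these two copies, so $\bar\omega$ and $\omega$ have the same marginal on $MA_j$. Also $S(M)=S(\rho_2\boxplus\rho_2)\ge S(\rho_2)$ by \eqref{EPI}. Strong subadditivity, applied to the \emph{flattened} state, gives
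\[
S(\bar\omega)\le S(M)+\sum_{j=1}^3S(A_j|M)=6S(\rho_2)-2S(M)\le4S(\rho_2).
\]
Since $\bar\omega$ commutes with $\Gamma$,
\[
\DD(\omega\|\bar\omega)=\tfrac12\DD(\omega\|\bar\omega)+\tfrac12\DD(\Gamma\omega\Gamma\|\bar\omega)=S(\bar\omega)-S(\omega)\le4\kappa(\rho).
\]
For the same reason, and by (D2), $E(\rho)\le2\|\sqrt\omega-\sqrt{\bar\omega}\|_2\le4\sqrt{\kappa(\rho)}$. Now apply Theorem \ref{rigid}.
\end{proof}

\subsection{Switching deficits}\label{s43}

\begin{lemma}\label{switch}
For $0<\lambda\le\frac12$,
\[
2\,\delta_\lambda(\rho,\sigma)\ge\lambda(1-\lambda)\,\kappa(\rho)+\lambda^2\kappa(\sigma).
\]
\end{lemma}

\begin{proof}
Put $x=S(\rho)$, $y=S(\sigma)$, $z=S(\rho\boxplus_\lambda\sigma)$ and $s=\lambda x+(1-\lambda)y$. Take independent systems $X,X',Y,Y'$ in the states $\rho,\rho,\sigma,\sigma$, and define
\[
X_\pm=\frac{X\pm X'}{\sqrt2},\qquad Y_\pm=\frac{Y\pm Y'}{\sqrt2},\qquad M=aX_++bY_+,\qquad B_\pm=aX_-\pm bY_- .
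\]
The pair $MB_+$ is a rotation of $(aX+bY,\,aX'+bY')$, and $MB_-$ is a rotation of $(aX+bY',\,aX'+bY)$. Both have entropy $2z$.

The vectors $(a,b)$, $(a,-b)$, $(1,0)$ with weights $\frac12$, $\frac12$, $1-2\lambda$ decompose $(1-\lambda)\mathrm{Id}$. By (E2),
\[
(1-\lambda)S(X_-Y_-|M)\le2z-S(M)+(1-2\lambda)S(X_-|M).
\]
With the chain rule, this becomes
\begin{equation}\label{three}
2z\ge(1-\lambda)S(M)+\lambda S(MX_-Y_-)+(1-2\lambda)S(Y_-|X_-M).
\end{equation}
We bound the three terms separately. By \eqref{EPI},
\[
S(M)\ge s+\lambda\kappa(\rho)+(1-\lambda)\kappa(\sigma).
\]
By (E1), followed by $S(X_-)\ge x$ and $S(Y_-)\ge y$, which are cases of \eqref{EPI},
\begin{align*}
S(MX_-Y_-)&\ge S(X_-)+S(Y_-)+\lambda\big(2x-S(X_-)\big)+(1-\lambda)\big(2y-S(Y_-)\big)\\
&\ge2s+(1-\lambda)x+\lambda y .
\end{align*}
Finally, $M$ is a subsystem of $X_+Y_+$, so strong subadditivity gives
\[
S(Y_-|X_-M)\ge S(Y_-|X_-X_+Y_+)=S(Y_-|Y_+)=y-\kappa(\sigma).
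\]
Insert these bounds in \eqref{three}. The terms without $\kappa$ add up to $2s$, and the coefficient of $\kappa(\sigma)$ is $(1-\lambda)^2-(1-2\lambda)=\lambda^2$.
\end{proof}

For small $\lambda$, the factor $\lambda^2$ is too weak. We repair this by merging copies of the lighter input until the weights are comparable.

\begin{lemma}\label{merge}
Let $0<\lambda\le\frac12$. There are an integer $m\ge1$ and $\lambda_*\in(\frac13,\frac12]$, depending only on $\lambda$, such that for all $\rho,\sigma$,
\[
\frac{\delta_{\lambda_*}(\rho_m,\sigma)}{\lambda_*}\le\frac{\delta_\lambda(\rho,\sigma)}\lambda .
\]
\end{lemma}

\begin{proof}
Take independent systems $X_1,X_2,X_3$ in the states $\rho,\rho,\sigma$. Set
\[
w_1=w_2=\frac\lambda{1+\lambda},\qquad w_3=\frac{1-\lambda}{1+\lambda},\qquad\lambda'=\frac{2\lambda}{1+\lambda}.
\]
Let $v=(\sqrt{w_i})_{i\le3}$ and $U=\sum v_iX_i$, whose state is $\rho_2\boxplus_{\lambda'}\sigma$. Let $U_i$ be the normalized sum with $X_i$ left out. The projections $p_i$ of the coordinate vectors onto the plane $v^\perp$ satisfy $|p_i|^2=1-w_i$ and $\sum p_ip_i^{\mathsf T}=\mathrm{Id}_{v^\perp}$. The span of $v$ and $p_i$ corresponds to the independent pair $X_iU_i$. Hence (E2), conditioned on $U$, yields
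\[
\sum_iS(X_i)-S(U)\le\sum_i(1-w_i)\big(S(X_i)+S(U_i)-S(U)\big).
\]
As $\sum(1-w_i)=2$, this reads $S(U)+\sum w_iS(X_i)\le\sum(1-w_i)S(U_i)$. The states of $U_1,U_2$ are $\rho\boxplus_\lambda\sigma$, and that of $U_3$ is $\rho_2$. Therefore
\[
S(U)+\lambda'S(\rho)+(1-\lambda')S(\sigma)\le\frac2{1+\lambda}S(\rho\boxplus_\lambda\sigma)+\lambda'S(\rho_2),
\]
which is the same as $\delta_{\lambda'}(\rho_2,\sigma)/\lambda'\le\delta_\lambda(\rho,\sigma)/\lambda$.

The map $\lambda\mapsto\lambda'$ doubles the ratio $\lambda/(1-\lambda)$. Iterate it $J\ge0$ times, until this ratio lies in $(\frac12,1]$, and take $m=2^J$.
\end{proof}

\begin{corollary}\label{each}
For $0<\lambda\le\frac12$ there are Gaussian states $G_1,G_0$ with
\[
\max\big(d(\rho,G_1)^2,\,d(\sigma,G_0)^2\big)\le1536\,\delta_\lambda(\rho,\sigma)/\lambda .
\]
\end{corollary}

\begin{proof}
Lemma \ref{switch} gives $\kappa(\rho)\le4\delta_\lambda(\rho,\sigma)/\lambda$. Applied to $(\rho_m,\sigma)$ and combined with Lemma \ref{merge}, it gives
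\[
\kappa(\sigma)\le2\delta_{\lambda_*}(\rho_m,\sigma)/\lambda_*^2\le6\delta_\lambda(\rho,\sigma)/\lambda .
\]
Now use Lemma \ref{flat}.
\end{proof}

\subsection{Comparing the covariance matrices}\label{s44}

It remains to show that $G_0$ and $G_1$ are close up to a displacement. Entropy is not continuous for $d$, so we cannot simply substitute them for $\sigma$ and $\rho$ in the deficit. Instead we extract from the deficit a conditional mutual information, to which (E3) applies.

For centered Gaussian states $G_0,G_1$ with covariances $V_0,V_1$, let $G_t$ be the centered Gaussian state with covariance $(1-t)V_0+tV_1$, for $0\le t\le1$. The following lemma is proved in the appendix.

\begin{lemma}\label{segment}
If $0\le x<y\le1$ and $y-x\ge\frac14$, then $d(G_0,G_1)\le2496\,d(G_x,G_y)$.
\end{lemma}

Let $\gamma$ be a centered Gaussian state. Take independent systems $X,Y,X',Y'$ in the states $\rho,\sigma,\gamma,\gamma$, and apply \eqref{rule} to $(X,Y)$ and to $(X',Y')$. By (G2), the outputs $Z',T'$ are independent copies of $\gamma$, and they are independent of $ZT$. Write $X_\pm=(X\pm X')/\sqrt2$, and define $Y_\pm,Z_\pm,T_\pm$ likewise. Then $(Z_\pm,T_\pm)$ is the image of $(X_\pm,Y_\pm)$ under \eqref{rule}.

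\begin{lemma}\label{ancilla}
With this notation,
\[
\delta_\lambda(\rho\boxplus\gamma,\sigma\boxplus\gamma)+I(Z_-:T_+|Z_+)\le\delta_\lambda(\rho,\sigma).
\]
\end{lemma}

\begin{proof}
We have
\[
S(Z)+S(\gamma)=S(Z_+Z_-)=S(Z_+)+I(Z_-:T_+|Z_+)+S(Z_-|X_+Y_+).
\]
By definition, $S(Z_+)=\delta_\lambda(\rho\boxplus\gamma,\sigma\boxplus\gamma)+\lambda S(X_+)+(1-\lambda)S(Y_+)$. By (E1), the last term above is at least $\lambda S(X_-|X_+)+(1-\lambda)S(Y_-|Y_+)$. It remains to use $S(X_+X_-)=S(\rho)+S(\gamma)$ and $S(Y_+Y_-)=S(\sigma)+S(\gamma)$.
\end{proof}

\begin{lemma}\label{balanced}
Let $\frac13\le\lambda\le\frac12$. If $G_0,G_1$ are centered Gaussian states with $d(\rho,G_1)\le\eps$ and $d(\sigma,G_0)\le\eps$, then
\[
d(G_0,G_1)\le C\big(\eps+\sqrt{\delta_\lambda(\rho,\sigma)}\,\big).
\]
\end{lemma}

\begin{proof}
Choose $\gamma=G_\lambda$ in the construction above. Let $\omega$ be the joint state of the four systems, and $\tilde\omega$ the joint state when $\rho,\sigma$ are replaced by $G_1,G_0$. Then $d(\omega,\tilde\omega)\le2\eps$. Under $\tilde\omega$, both $Z$ and $Z'$ are in the state $\gamma$, so $\tilde\omega_{Z_-Z_+}=\gamma\otimes\gamma$.

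By Lemma \ref{ancilla} and (E3), some channel $\mathcal R$ from $Z_+$ to $Z_+T_+$ recovers $\omega_{Z_-Z_+T_+}$ from $\omega_{Z_-Z_+}$ within distance $\sqrt{\delta_\lambda(\rho,\sigma)}$. By (D1),
\[
d\big(\tilde\omega_{Z_-Z_+T_+},\,\gamma\otimes\mathcal R\gamma\big)\le\eta:=4\eps+\sqrt{\delta_\lambda(\rho,\sigma)} .
\]
Discard $Z_+$. Then $\tilde\omega_{Z_-T_+}$ is within $\eta$ of $\gamma\otimes\tau$ for some state $\tau$. Moreover $\tilde\omega_{Z_-T_+}=\tilde\omega_{Z_+T_+}$, because $\tilde\omega$ is invariant under $Z'\mapsto-Z'$. Since $\Pi\gamma\Pi=\gamma$, the reflection $Z_+\mapsto-Z_+$ moves $\tilde\omega_{Z_+T_+}$ by at most $2\eta$.

This reflection sends $X_+=aZ_+-bT_+$ to $(b^2-a^2)X_+-2ab\,Y_+$. Under $\tilde\omega$, the systems $X_+,Y_+$ are independent, in the states $G_y$ and $G_{y-1/2}$ with $y=(1+\lambda)/2$. The reflected system is therefore in the state $G_x$, where
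\[
y-x=2a^2b^2=2\lambda(1-\lambda)\ge\tfrac49 .
\]
Thus $d(G_x,G_y)\le2\eta$, and Lemma \ref{segment} concludes.
\end{proof}

To reach small $\lambda$ we want to apply Lemma \ref{merge}. However, $\rho_m$ may be far from $G_1$ even though $\rho$ is close to it, because of rare components with many photons. We first filter these out.

\begin{lemma}\label{unbalanced}
Let $0<\lambda\le\frac12$ and $0<\eps\le\frac14$. Suppose that $\delta_\lambda(\rho,\sigma)\le\lambda\eps^2$, and that $G_0,G_1$ are centered Gaussian states with $d(\rho,G_1)\le\eps$ and $d(\sigma,G_0)\le\eps$. Then
\[
d(G_0,G_1)\le C\eps\sqrt{\log(1/\eps)} .
\]
\end{lemma}

\begin{proof}
Put $\rho'=\rho\boxplus G_1$ and $\sigma'=\sigma\boxplus G_1$. Then $d(\sigma',G_{1/2})\le\eps$ by (D1), and $\delta_\lambda(\rho',\sigma')\le\lambda\eps^2$ by Lemma \ref{ancilla}.

\emph{Filtering.} Consider the vectors $\phi=\sqrt\rho$ and $g=\sqrt{G_1}$ of $\HH_{2n}$. Choose a metaplectic $W$ with $Wg=\Omega$, and expand $W\phi=\sum_k\phi_k$ according to the photon number. By (D2), $\|\phi_0\|^2\ge(1-\eps^2)^2\ge1-2\eps^2$.

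Mix $\phi$ with $g$ on a balanced beam splitter, and measure whether the second output is $g$. By (G1) we may compute after applying $W$ to both systems. The answer is yes with probability
\[
1-p=\sum_k2^{-k}\|\phi_k\|^2\ge1-2\eps^2\ge\tfrac78,
\]
and the first output is then the unit vector $\chi$ given by $W\chi=(1-p)^{-1/2}\sum_k2^{-k/2}\phi_k$. Since $k2^{-k}\le\frac12$,
\begin{equation}\label{few}
\langle W\chi,NW\chi\rangle\le\frac{\eps^2}{1-p}\le2\eps^2 .
\end{equation}
Averaging over the two answers and restricting to the first $n$ modes, we obtain $\rho'=(1-p)\hat\rho+p\check\rho$, where $\hat\rho$ is the reduced state of $\chi$. Both states have finite energy; if $p=0$, take $\check\rho=\hat\rho$.

Let $h$ be the binary entropy. We use concavity for $S(\rho'\boxplus_\lambda\sigma')$, the bound $S(\rho')\le(1-p)S(\hat\rho)+pS(\check\rho)+h(p)$, and $\delta_\lambda(\check\rho,\sigma')\ge0$. This gives $\delta_\lambda(\rho',\sigma')\ge(1-p)\delta_\lambda(\hat\rho,\sigma')-\lambda h(p)$, so that
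\begin{equation}\label{filtered}
\delta_\lambda(\hat\rho,\sigma')/\lambda\le2\big(\eps^2+h(2\eps^2)\big)\le C\eps^2\log(1/\eps).
\end{equation}

\emph{Merging.} Displace $\chi$ so that its mean vanishes. This displaces $\hat\rho$, which does not affect \eqref{filtered}. It also centers $W\chi$, which can only decrease the left side of \eqref{few}.

Let $\chi_m$ be the state of the normalized sum of $m$ independent copies of $\chi$. A normalized sum of centered copies has the same second moments as one copy. By (G1), $W\chi_mW^*$ thus has mean photon number at most $2\eps^2$. By \eqref{markov}, $\langle g,\chi_mg\rangle\ge1-2\eps^2$. Restricting to $n$ modes, we get
\[
d(\hat\rho_m,G_1)\le\sqrt2\,\eps\qquad\text{for every }m .
\]
Take $m,\lambda_*$ from Lemma \ref{merge}. By \eqref{filtered}, $\delta_{\lambda_*}(\hat\rho_m,\sigma')\le C\eps^2\log(1/\eps)$. Lemma \ref{balanced}, applied to $\hat\rho_m,\sigma'$ and the Gaussian states $G_1,G_{1/2}$, gives $d(G_{1/2},G_1)\le C\eps\sqrt{\log(1/\eps)}$. We conclude by Lemma \ref{segment} with $x=\frac12$ and $y=1$.
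\end{proof}

\subsection{Proof of the main result}\label{s45}

All the constants so far are independent of $n$. This lets us remove the logarithm by taking tensor powers.

\begin{proof}[Proof of Theorem \ref{main}]
Exchanging $\rho$ and $\sigma$ if needed, assume $\lambda\le\frac12$. Put $\eta^2=1536\,\delta_\lambda(\rho,\sigma)/\lambda$. Corollary \ref{each} provides Gaussian states $G_1,G_0$ within distance $\eta$ of $\rho,\sigma$ respectively. After displacing $\rho$ and $\sigma$, we may assume that $G_1$ and $G_0$ are centered.

Fix an absolute $\eps_0\in(0,\frac14]$ for which the bound in Lemma \ref{unbalanced} is at most $1/\sqrt2$. We claim that
\begin{equation}\label{claim}
d(G_0,G_1)\le2\eta/\eps_0 .
\end{equation}
This is clear if $\eta\ge\eps_0$. Otherwise, let $k\ge1$ be an integer with $k\eta^2\le\eps_0^2$. Then $\delta_\lambda(\rho^{\otimes k},\sigma^{\otimes k})\le\lambda\eps_0^2$. By multiplicativity of $F$, the states $\rho^{\otimes k},\sigma^{\otimes k}$ are within $\sqrt k\,\eta\le\eps_0$ of $G_1^{\otimes k},G_0^{\otimes k}$. Lemma \ref{unbalanced}, for $kn$ modes, gives $F(G_0,G_1)^k\ge\frac12$. Therefore
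\[
d(G_0,G_1)^2\le-\log F(G_0,G_1)\le\frac{\log2}k .
\]
If $\eta>0$, the largest admissible $k$ is at least $\eps_0^2/(2\eta^2)$, and \eqref{claim} follows. If $\eta=0$, let $k\to\infty$.

We now have $d(\rho,G_1)\le\eta$ and $d(\sigma,G_1)\le(1+2/\eps_0)\eta$. Undoing the two displacements turns $G_1$ into two Gaussian states $G,G'$ with the same covariance matrix. Since $\eta^2\le1536\,\delta_\lambda(\rho,\sigma)/(\lambda(1-\lambda))$, this proves \eqref{maineq}.
\end{proof}

\begin{remark}
The constant $c$ can be computed from the proof, but it is very small and we have not tried to optimize it. Our argument concerns the linear form \eqref{EPI}. We make no claim about stability of the exponential form of \cite{DMG}.
\end{remark}

\section{Testing Gaussianity}\label{s5}

The collision $\Gamma$ is also an observable. We describe the resulting test in section \ref{s51} and analyze it in section \ref{s52}.

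\subsection{Statement of the result}\label{s51}

Send four copies of a unit vector $\psi\in\HH_n$ through the beam splitters \eqref{hadamard}, and count the photons in $A_1,A_2,A_3$. \emph{Reject} if the total is odd. This measures $\Gamma$, so the rejection probability is
\[
p(\psi)=\tfrac14\|\psi^{\otimes4}-\Gamma\psi^{\otimes4}\|^2 .
\]
By (D1) and (G3), $\dist(\psi)$ is the trace distance from $\psi$ to the set of pure Gaussian states.

\begin{theorem}\label{test}
For every $n$ and every unit vector $\psi\in\HH_n$,
\begin{equation}\label{twosided}
\frac{\dist(\psi)^2}{128}\le p(\psi)\le4\dist(\psi)^2 .
\end{equation}
Hence $4\lceil256/\eps^2\rceil$ copies suffice to accept every Gaussian vector with certainty, and to reject with probability at least $\frac23$ whenever $\dist(\psi)\ge\eps$. With $O(\eps^{-2})$ copies one can also distinguish $\dist(\psi)\le\eps/32$ from $\dist(\psi)\ge\eps$ with error at most $\frac13$. For $\eps\le\frac1{16}$, any procedure for either task needs at least $1/(100\eps^2)$ copies.
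\end{theorem}

\subsection{Proof of the result}\label{s52}

\begin{proof}
Write $\Psi=\psi^{\otimes4}$ and $p=p(\psi)$, so that $\langle\Psi,\Gamma\Psi\rangle=1-2p$. A pure state is its own square root, so \eqref{defE} gives
\[
E(\psi)^2=2-2(1-2p)^2\le8p .
\]
The lower bound in \eqref{twosided} follows from Theorem \ref{rigid}. For a Gaussian vector $g$, (G1) gives $\Gamma g^{\otimes4}=g^{\otimes4}$. Hence $p\le1-|\langle g,\psi\rangle|^8\le4\,d(\psi,g)^2$, which is the upper bound.

Repeat the test $\lceil256/\eps^2\rceil$ times. A Gaussian vector is never rejected, while a vector with $\dist(\psi)\ge\eps$ passes every round with probability at most $e^{-2}$. For the second task, one must distinguish $p\le\eps^2/256$ from $p\ge\eps^2/128$. By Chebyshev's inequality, $O(\eps^{-2})$ rounds suffice.

For the last assertion, take $\psi=\sqrt{1-t^2}\,\Omega+t\phi_3$, where $\phi_3$ is a three-photon unit vector and $t=16\eps/5\le\frac15$. Lemma \ref{gap} gives $\sqrt{p(\psi)}\ge5t/8$, so $\dist(\psi)\ge\eps$ by \eqref{twosided}. The trace distance between $\psi^{\otimes k}$ and $\Omega^{\otimes k}$ is at most $t\sqrt k$, and it must be at least $\frac13$. Thus $k\ge1/(9t^2)\ge1/(100\eps^2)$.
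\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{segment}}

\begin{proof}
Write $\Delta=d(G_0,G_1)$ and $\eta=d(G_x,G_y)$, and suppose first that $\Delta\le\frac14$. We bound the two ends of the segment by a fraction of $\Delta$, and its interior by a multiple of $\eta$.

\emph{The ends.} Let $g_i=\sqrt{G_i}$ for $i=0,1$, and let $W$ be metaplectic with $Wg_0=\Omega$. By (G4) and (D2),
\[
\langle Wg_1,NWg_1\rangle\le|\langle g_0,g_1\rangle|^{-4}-1\le(1-\Delta^2)^{-4}-1\le5\Delta^2 .
\]
The reduced state of $g_1\boxplus_tg_0$ is $G_t$. By (G1), $W$ conjugates $g_1\boxplus_tg_0$ to $\LL_t(Wg_1)$, whose mean photon number is at most $5t\Delta^2$. By \eqref{markov} and (D1), $d(G_0,G_t)^2\le5t\Delta^2$. The same argument applies at the other end, so
\[
d(G_0,G_{1/80})+d(G_{79/80},G_1)\le\Delta/2 .
\]

\emph{The interior.} Let $\ell=1/320$ and $\mu=\ell/(y-x)\le4\ell$. For $z\in[4\ell,1-4\ell]$, the number $u=(z-\mu x)/(1-\mu)$ lies in $[0,1]$. By (G2), the channel $\rho\mapsto\rho\boxplus_\mu G_u$ sends $G_x$ to $G_z$ and $G_y$ to $G_{z+\ell}$. Hence $d(G_z,G_{z+\ell})\le\eta$. It takes $312$ such steps to go from $1/80$ to $79/80$. We obtain $\Delta\le\Delta/2+312\eta$, that is, $\Delta\le624\eta$.

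Now suppose that $\Delta>\frac14$. By continuity there is $\nu$ with $d(\LL_\nu G_0,\LL_\nu G_1)=\frac14$. Loss acts affinely on covariances, so $(\LL_\nu G_t)_t$ is the segment joining these two states. The first case gives
\[
\tfrac14\le624\,d(\LL_\nu G_x,\LL_\nu G_y)\le624\,\eta ,
\]
and therefore $\Delta\le1\le2496\,\eta$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BBN} K. Ball, F. Barthe, A. Naor. Entropy jumps in the presence of a spectral gap. \emph{Duke Math. J.} 119 (2003).
\bibitem{BE} G. Bianchi, H. Egnell. A note on the Sobolev inequality. \emph{J. Funct. Anal.} 100 (1991).
\bibitem{CJM} F. Cao, P.-E. Jabin, S. Motsch. Entropy dissipation and propagation of chaos for the uniform reshuffling model. arXiv:2104.01302.
\bibitem{CM} E. Carlen, J. Maas. Gradient flow and entropy inequalities for quantum Markov semigroups with detailed balance. \emph{J. Funct. Anal.} 273 (2017).
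\bibitem{CS} E. Carlen, A. Soffer. Entropy production by block variable summation and central limit theorems. \emph{Comm. Math. Phys.} 140 (1991).
\bibitem{Christ} M. Christ. A sharpened Riesz--Sobolev inequality. arXiv:1706.02007.
\bibitem{Courtade} T. Courtade. A strong entropy power inequality. \emph{IEEE Trans. Inform. Theory} 64 (2018).
\bibitem{CFP} T. Courtade, M. Fathi, A. Pananjady. Quantitative stability of the entropy power inequality. \emph{IEEE Trans. Inform. Theory} 64 (2018).
\bibitem{Cuesta} J. Cuesta. A stable quantum Darmois--Skitovich theorem. arXiv:1902.05298.
\bibitem{DH} G. De Palma, S. Huber. The conditional entropy power inequality for quantum additive noise channels. \emph{J. Math. Phys.} 59 (2018).
\bibitem{DMG} G. De Palma, A. Mari, V. Giovannetti. A generalization of the entropy power inequality to bosonic quantum systems. \emph{Nature Photonics} 8 (2014).
\bibitem{DT18} G. De Palma, D. Trevisan. The conditional entropy power inequality for bosonic quantum systems. \emph{Comm. Math. Phys.} 360 (2018).
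\bibitem{DT24} G. De Palma, D. Trevisan. The generalized strong subadditivity of the von Neumann entropy for bosonic quantum systems. \emph{J. Math. Phys.} 65 (2024).
\bibitem{DEFFL} J. Dolbeault, M. Esteban, A. Figalli, R. Frank, M. Loss. Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence. \emph{Camb. J. Math.} 13 (2025).
\bibitem{EM} R. Eldan, D. Mikulincer. Stability of the Shannon--Stam inequality via the F\"ollmer process. arXiv:1903.07140.
\bibitem{EGK} N. El Fartass, L. Gavalakis, I. Kontoyiannis. $L^1$ stability of the entropy power inequality in $\R^d$ without moment assumptions. arXiv:2611.27790.
\bibitem{FR} O. Fawzi, R. Renner. Quantum conditional mutual information and approximate Markov chains. \emph{Comm. Math. Phys.} 340 (2015).
\bibitem{Folland} G. Folland. \emph{Harmonic Analysis in Phase Space}. Princeton University Press, 1989.
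\bibitem{GK} L. Gavalakis, I. Kontoyiannis. Conditions for equality and stability in Shannon's and Tao's entropy power inequalities. arXiv:2509.14021.
\bibitem{GN} Y. Geng, C. Nair. The capacity region of the two-receiver Gaussian vector broadcast channel with private and common messages. \emph{IEEE Trans. Inform. Theory} 60 (2014).
\bibitem{Girardi} F. Girardi, F. Witteveen, F. A. Mele, L. Bittel, S. Oliviero, D. Gross, M. Walter. Is it Gaussian? Testing bosonic quantum states. arXiv:2510.07305.
\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners, T. Tao. On a conjecture of Marton. \emph{Ann. of Math.} 201 (2025).
\bibitem{GNW} D. Gross, S. Nezami, M. Walter. Schur--Weyl duality for the Clifford group with applications. \emph{Comm. Math. Phys.} 385 (2021).
\bibitem{HM} A. Harrow, A. Montanaro. Testing product states, quantum Merlin--Arthur games and tensor optimization. \emph{J. ACM} 60 (2013).
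\bibitem{ILW} B. Ibinson, N. Linden, A. Winter. Robustness of quantum Markov chains. \emph{Comm. Math. Phys.} 277 (2008).
\bibitem{KS} R. K\"onig, G. Smith. The entropy power inequality for quantum systems. \emph{IEEE Trans. Inform. Theory} 60 (2014).
\bibitem{OP} M. Ohya, D. Petz. \emph{Quantum Entropy and Its Use}. Springer, 1993.
\bibitem{Serafini} A. Serafini. \emph{Quantum Continuous Variables}. CRC Press, 2017.
\bibitem{SFR} D. Sutter, O. Fawzi, R. Renner. Universal recovery map for approximate Markov chains. \emph{Proc. R. Soc. A} 472 (2016).
\bibitem{Tom} M. Tomamichel. \emph{Quantum Information Processing with Finite Resources}. Springer, 2016.
\end{thebibliography}

\end{document}
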